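\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Supp}{\operatorname{Supp}}
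\newcommand{\tr}{\operatorname{tr}_\omega}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title[$\pi_1$-small divisors and a question of Nori]{$\pi_1$-small divisors, property (T), and a question of Nori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hao showed that a $\pi_1$-small divisor of positive self-intersection on a quasiprojective variety forces the complex linear representations of the fundamental group to be finite. We prove, under a weaker condition at the boundary, that every quotient of the fundamental group in which such a divisor becomes small has Kazhdan's property (T). We then show that these quotients can be infinite. This gives a negative answer to Nori's question whether the normalization of a curve of positive self-intersection on a smooth projective surface normally generates a subgroup of finite index. The special case of rational curves on smooth surfaces remains open.
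\end{abstract}

\maketitle

\section{Introduction}

An ample curve on a smooth projective surface $X$ carries the whole fundamental group of $X$, and the weak Lefschetz theorems ask how much of it survives on the normalization. For an irreducible curve $C\subset X$ with normalization $\widehat C$, put $\delta(C)\coloneqq p_a(C)-g(\widehat C)$. Nori \cite{Nori83} proved that if $C$ has smooth branches and $C^2>2\delta(C)$, then the image of $\pi_1(\widehat C)$ has finite index in $\pi_1(X)$; see also \cite{NR98}. For a divisor $Y=\sum n_iY_i$, let $N(Y)\lhd\pi_1(X)$ be the normal subgroup generated by the images of the groups $\pi_1(\widehat Y_i)$. Nori asked what happens under positivity alone (\cite{Nori83}; see \cite[Problem 2.4]{Lib21}).

\begin{question}[Nori]\label{Q:Nori}
Let $Y$ be an effective divisor with $Y^2>0$ on a smooth projective surface $X$. Is $\pi_1(X)/N(Y)$ finite? In particular, is $\pi_1(X)$ finite if $Y$ is a rational curve?
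\end{question}

The main general evidence for a positive answer comes from linear representations, through the work of Lasell and Ramachandran \cite{LR96} and Zuo \cite{Zuo99}. Hao extended it to open varieties of any dimension. To state his result, let $X$ be a smooth projective variety of dimension $n\geq2$, let $D=\sum D_j$ be a simple normal crossing divisor, and put $U\coloneqq X-D$. Let $Y=\sum n_iY_i$ be a divisor having no component in common with $D$, and put $Y^o\coloneqq Y|_U$. Given a homomorphism $\rho\colon\pi_1(U)\to G$, we call $Y^o$ \textsl{$\rho$-small} if the fundamental group of a desingularization of each of its components has finite image in $G$. When $\rho$ is the identity, one says \textsl{$\pi_1$-small}.

\begin{theorem}[{Hao \cite[Theorem 1.4]{Hao21}}]\label{Thm:Hao}
Suppose that $Y^o$ is $\pi_1$-small, that $\Supp Y$ contains no component of $D_j\cap D_k$ for $j\neq k$, and that $Y^2\cdot H^{n-2}>0$ for an ample divisor $H$. Then all representations $\pi_1(U)\to\GL(m,\C)$ have finite image.
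\end{theorem}

\begin{remark}
The linear theory has since been completed by the construction of Shafarevich morphisms for linear representations, due to Bakker, Brunebarbe and Tsimerman \cite{BBT24} over $\C$ and to Deng and Yamanoi \cite{DY24} in positive characteristic. Its limits are also known now. Hu and Wu \cite{HW26} found projective surfaces with infinite fundamental group and no nontrivial linear representation. The Shafarevich conjecture, which would have settled the case of rational curves, is disproved in \cite{OAI26}.
\end{remark}

Our first theorem constrains the group itself, and not only its linear quotients. Let $\gamma_j\in\pi_1(U)$ denote a meridian of $D_j$.

\begin{theorem}\label{Thm:main}
Let $X$, $D$, $U$, $Y$ be as above, and let $\rho\colon\pi_1(U)\to G$ be a surjection onto an arbitrary group. Suppose that
\begin{enumerate}
\item\label{h1} $Y^o$ is $\rho$-small,
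\item\label{h2} $\rho(\gamma_j)$ and $\rho(\gamma_k)$ have finite order whenever $j\ne k$ and $\Supp Y$ contains a component of $D_j\cap D_k$, and
\item\label{h3} $Y^2\cdot H^{n-2}>0$ for some ample divisor $H$.
\end{enumerate}
Then $G$ has Kazhdan's property \textup{(T)}. Moreover, every representation $G\to\GL(m,\K)$ over any field $\K$ has finite image.
\end{theorem}

\begin{remark}
(a) It follows that $G$ is finite if it is amenable or, more generally, has the Haagerup property (see \cite{BHV08}). So Question \ref{Q:Nori} has a positive answer when $\pi_1(X)/N(Y)$ is such a group.

(b) Assumption (\ref{h2}) is necessary for $G$ to be finite. Hence, under (\ref{h1}) and (\ref{h3}), a linear group $G$ is finite if and only if (\ref{h2}) holds. The assumption cannot be dropped: take for $D$ two lines in $\mathbb P^2$ and for $Y$ a third line through their common point. Then $Y^o\simeq\C$ and $\pi_1(U)=\Z$.

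(c) The new assertion is property (T). The last sentence of the theorem is a short deduction from \cite{BBT24} and \cite{DY24}.
\end{remark}

In the projective case, the klt hypothesis of \cite[Corollary 1.6]{Hao21} can be removed.

\begin{corollary}\label{Cor:normal}
Let $X$ be a normal projective variety of dimension $n\geq2$ with an ample divisor $H$. If $X$ carries a $\pi_1$-small $\Q$-Cartier divisor $Y$ with $Y^2\cdot H^{n-2}>0$, then $\pi_1(X)$ has property \textup{(T)}, and its linear representations over any field have finite image.
\end{corollary}

The same method gives finiteness in a range below Nori's bound $2\delta$.

\begin{proposition}\label{Prop:Kesten}
Let $C$ be an irreducible curve on a smooth projective surface $X$ with $\delta\coloneqq\delta(C)\geq1$. If $C^2>2\delta-2\sqrt{2\delta-1}$, then $\pi_1(X)/N(C)$ is finite.
\end{proposition}

One would like to conclude in Theorem \ref{Thm:main} that $G$ is finite. Question \ref{Q:Nori} asks for this when $n=2$, $D=0$ and $G=\pi_1(X)/N(Y)$. Our second theorem shows that it is false, even for irreducible curves that come arbitrarily close to Nori's bound.

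\begin{theorem}\label{Thm:counter}
Question \ref{Q:Nori} has a negative answer. More precisely:
\begin{enumerate}
\item\label{c1} For every $\epsilon\in(0,1)$ there are a smooth compact ball quotient surface $X$ and an irreducible curve $C\subset X$ with smooth branches such that
\[C^2>(2-\epsilon)\,\delta(C)>0\]
and $\pi_1(X)/N(C)$ surjects onto an infinite hyperbolic group.
\item\label{c2} There are a smooth compact ball quotient surface $X$ and a reduced ample divisor $Y\subset X$ such that $\pi_1(X)/N(Y)$ is an infinite hyperbolic group.
\end{enumerate}
\end{theorem}

Thus the coefficient $2$ of $\delta$ is optimal, both in Nori's theorem and in Proposition \ref{Prop:Kesten}. By Theorem \ref{Thm:main}, the hyperbolic groups above have property (T) and no infinite linear quotient, so the linear theory cannot detect these examples. Finiteness also fails in Corollary \ref{Cor:normal}, already for rational curves.

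\begin{corollary}\label{Cor:rational}
There are a normal projective surface $S$ and an effective ample Cartier divisor on $S$, all of whose components are rational curves, such that $\pi_1(S)$ is an infinite hyperbolic group.
\end{corollary}

The curves in Theorem \ref{Thm:counter} have large genus, and the surface $S$ is singular. We do not decide whether a \emph{smooth} projective surface with infinite fundamental group can contain a rational curve, or a $\pi_1$-small divisor, of positive self-intersection. By Theorem \ref{Thm:main}, its fundamental group would have property (T).

For the proof of Theorem \ref{Thm:main}, we lift the divisor to a compact divisor $Z$ on the covering with group $G$ and regard $\sum_g(Z\cdot gZ)\,g$ as an element of the group ring. It is positive in the trivial representation. By a Hodge index theorem, it is nonpositive in every unitary representation without invariant vectors. This argument belongs to the $L^2$ tradition of \cite{Gro91,NR98}. Hodge theory with coefficients in flat Hilbert bundles was related to property (T) by Mok \cite{Mok95} and by Korevaar and Schoen \cite{KS97}. The reduction to a surface and the use of Kawamata's covering follow \cite{Hao21}.

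For Theorem \ref{Thm:counter}, we take an ample totally geodesic curve on a ball quotient, provided by M\"oller and Toledo \cite{MT15}. Its fundamental group is malnormal and quasiconvex, so the Dehn filling theorem of Osin \cite{Osi07} and Groves--Manning \cite{GM08} makes it finite in an infinite quotient. A congruence cover then makes it trivial. The idea of looking for infinite quotients in which the components of a curve become finite goes back to Bogomolov and Katzarkov \cite{BK98}, who applied it to fibres of fibrations. Hyperbolic groups without infinite linear quotients were known before; see \cite{Kap05}.

\subsection*{Notation}
\begin{itemize}
\item Varieties are complex and irreducible. Base points are omitted.
\item Hyperbolic groups are word hyperbolic, and $\nc{\Lambda}$ denotes the normal closure of a subgroup $\Lambda$.
\item The coefficients of a divisor may have either sign.
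\end{itemize}

\section{Preliminaries}

\subsection{Small subvarieties}\label{sect:small}

\begin{definition}
Let $U$ be a normal variety and $\rho\colon\pi_1(U)\to G$ a homomorphism. A subvariety $Z\subset U$ is \textsl{$\rho$-small} if $\pi_1(\widehat Z)\to G$ has finite image for a desingularization $\widehat Z$ of $Z$. A divisor is $\rho$-small if all its components are.
\end{definition}

Removing a proper closed subset from a normal variety induces a surjection on fundamental groups. So smallness can be tested on any dense Zariski open subset of the smooth locus $Z_{\rm reg}$. In particular, let $f\colon U'\to U$ be a morphism and $Z$ a $\rho$-small subvariety. If $Z'\subset U'$ is a subvariety such that $f(Z')$ lies in $Z$ and meets $Z_{\rm reg}$, then $Z'$ is $(\rho\circ f_*)$-small.

\subsection{Property (T)}

A discrete group $G$ has \textsl{property \textup{(T)}} if there are a finite set $\Sigma\subset G$ and $\kappa>0$ such that
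\[\max_{g\in\Sigma}\|\sigma(g)v-v\|\geq\kappa\|v\|\]
for every unitary representation $(\sigma,\cH)$ without nonzero invariant vectors and every $v\in\cH$. A group has property (T) if a subgroup of finite index does \cite[Theorem 1.7.1]{BHV08}.

\subsection{Shafarevich morphisms}

We need only the following consequence of their existence.

\begin{theorem}[Bakker--Brunebarbe--Tsimerman, Deng--Yamanoi]\label{Thm:Sh}
Let $M$ be a smooth quasiprojective variety and $\tau\colon\pi_1(M)\to\GL(m,\K)$ a representation over any field. Let $P\subset M$ be a connected reduced projective curve whose components are $\tau$-small. Then $\pi_1(P)\to\GL(m,\K)$ has finite image.
\end{theorem}

In positive characteristic this is the implication (c)$\Rightarrow$(b) of \cite[Theorem A]{DY24}. In characteristic zero we may take $\K=\C$, as $\pi_1(M)$ is finitely generated. By \cite[Theorem 1.3]{BBT24}, the local system $\tau$ is pulled back along a morphism $s$ from $M$ to a Deligne--Mumford stack, and $s$ contracts every connected variety over $M$ on which $\tau$ is trivial. Thus $s$ contracts each component of $P$, and hence $P$ itself, to a point. The monodromy on $P$ therefore factors through the finite inertia group of that point.

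\subsection{Dehn filling}

A subgroup $\Lambda\subset\Gamma$ is \textsl{malnormal} if $\Lambda\cap\gamma\Lambda\gamma^{-1}=\{1\}$ for all $\gamma\notin\Lambda$.

\begin{theorem}[Osin, Groves--Manning, Dahmani--Guirardel--Osin]\label{Thm:Dehn}
Let $\Lambda$ be a malnormal quasiconvex subgroup of a hyperbolic group $\Gamma$. There is a finite set $\Phi\subset\Lambda-\{1\}$ such that, for every normal subgroup $\Lambda'\lhd\Lambda$ of finite index disjoint from $\Phi$,
\begin{enumerate}
\item $\Gamma/\nc{\Lambda'}$ is hyperbolic, and
\item $\nc{\Lambda'}$ is a free product of conjugates of $\Lambda'$.
\end{enumerate}
\end{theorem}

Indeed, $\Gamma$ is hyperbolic relative to $\Lambda$ by \cite[Theorem 7.11]{Bow12}. The first assertion is then \cite[Theorem 1.1 and Corollary 1.2]{Osi07}; see also \cite{GM08}. The second is part of \cite[Theorem 2.27]{DGO17}.

\subsection{Totally geodesic curves on a ball quotient}\label{sect:ball}

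Let $E\coloneqq\Q(e^{2\pi i/8})$, a CM field with real subfield $\Q(\sqrt2)$. Consider on $E^3$ the hermitian form
\[h(z,w)\coloneqq z_1\bar w_1+z_2\bar w_2-\sqrt2\,z_3\bar w_3 .\]
It has signature $(2,1)$, and it is definite at the other real place of $\Q(\sqrt2)$. By the compactness criterion for arithmetic groups \cite[Chapter 4]{PR94},
\[\Gamma\coloneqq\{\gamma\in\SL(3,\cO_E)\mid\gamma\text{ preserves }h,\ \gamma\equiv1\bmod 3\}\]
is a cocompact lattice in $\SU(2,1)$. Suppose that a root of unity $\zeta$ is an eigenvalue of some $\gamma\in\Gamma$. Then $(\zeta-1)/3$ is an algebraic integer whose conjugates all have absolute value less than $1$, so $\zeta=1$. In particular, $\Gamma$ is torsion free and acts freely on the ball $\B$ of $h$-negative lines in $\C^3$. The quotient $X_0\coloneqq\Gamma\backslash\B$ is a smooth projective surface with ample canonical class, and $\Gamma=\pi_1(X_0)$ is hyperbolic.

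For $v\in E^3$ with $h(v,v)>0$, let $\D_v\subset\B$ be the totally geodesic disc of negative lines orthogonal to $v$. If $\gamma\in\Gamma$ preserves $\D_v$, then $\gamma v=\zeta v$ with $\zeta\in\cO_E$ and $\zeta\bar\zeta=1$. By Kronecker's theorem $\zeta$ is a root of unity, so $\zeta=1$. Hence the stabilizer of $\D_v$ is
\[\Lambda_v\coloneqq\{\gamma\in\Gamma\mid\gamma v=v\}.\]
This is a congruence subgroup of $\SU(v^\perp)$, and it acts cocompactly on $\D_v$. The immersion $\Lambda_v\backslash\D_v\to X_0$ is the normalization of a curve $C_v\subset X_0$. The union of the discs $\D_v$ is dense in $\B$, so there are infinitely many such curves. We recall how they are distributed \cite[Corollary 2.3 and Proposition 3.1]{MT15}.

\begin{theorem}[M\"oller--Toledo]\label{Thm:MT}
For any sequence of pairwise distinct curves $C_j=C_{v_j}$, one has $K_{X_0}\cdot C_j\to\infty$ and
\[\frac{[C_j]}{K_{X_0}\cdot C_j}\to\frac{[K_{X_0}]}{K_{X_0}^2}\quad\text{in }H^2(X_0,\R).\]
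In particular, $C_j$ is ample for large $j$, and $C_j^2/(K_{X_0}\cdot C_j)\to\infty$.
\end{theorem}

Finally, let $X\to X_0$ be a connected finite \'etale cover, and let $C$ be an irreducible component of the preimage of $C_v$. The canonical bundles of $\B$ and of $\D_v$ are, equivariantly, the third and second powers of the tautological line bundle. Hence $2g(\widehat C)-2=\frac23K_X\cdot C$, and adjunction gives
\begin{equation}\label{eq:prop}
C^2=2\delta(C)-\tfrac13K_X\cdot C .
\end{equation}

\section{Small divisors on quasiprojective varieties}

In this section we prove Theorem \ref{Thm:main}, Corollary \ref{Cor:normal} and Proposition \ref{Prop:Kesten}.

\subsection{A Hodge index theorem in the group ring}

Let $(M,\omega)$ be a connected complete K\"ahler surface and $\rho\colon\pi_1(M)\to G$ a surjection. Let $q\colon M_G\to M$ be the associated Galois covering. For a divisor $Z$ on $M_G$ with compact support, put
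\[\phi_Z(g)\coloneqq Z\cdot gZ\qquad(g\in G).\]
Since $G$ acts properly, $\phi_Z$ has finite support. Clearly $\phi_Z(g^{-1})=\phi_Z(g)$. As $\sum_g gZ=q^*q_*Z$, the projection formula gives
\begin{equation}\label{eq:sum}
\sum_{g\in G}\phi_Z(g)=(q_*Z)^2 .
\end{equation}

\begin{proposition}\label{Prop:Hodge}
Let $(\sigma,\cH)$ be a unitary representation of $G$ without nonzero invariant vectors. Then
\[\sum_{g\in G}\phi_Z(g)\,\langle\sigma(g)v,v\rangle\leq0\qquad\text{for all }v\in\cH.\]
In particular, if $G$ is infinite, then $Z^2\leq0$.
\end{proposition}

\begin{proof}
Replacing $\cH$ by the closed span of the orbit of $v$, we may assume that $\cH$ is separable. Let $\cE$ be the flat Hilbert bundle on $M$ defined by $\sigma$. An $\cE$-valued form on $M$ is an $\cH$-valued form $\alpha$ on $M_G$ with $g^*\alpha=\sigma(g)\alpha$ for all $g$. We use the pairing $\{\eta\otimes w,\eta'\otimes w'\}\coloneqq\langle w,w'\rangle\,\eta\wedge\overline{\eta'}$.

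Choose a hermitian metric on $\cO(Z)$ in which the canonical meromorphic section has norm $1$ outside a compact set. Its Chern form $\theta$ is a closed real $(1,1)$-form with compact support, Poincar\'e dual to $Z$. The form $\theta_g\coloneqq(g^{-1})^*\theta$ is dual to $gZ$. The locally finite sum
\[\alpha\coloneqq\sum_{g\in G}\theta_g\otimes\sigma(g)v\]
is equivariant, and defines a closed $\cE$-valued $(1,1)$-form on $M$ with compact support. Unfolding the second argument gives
\begin{equation}\label{eq:unfold}
\int_M\{\alpha,\alpha\}=\int_{M_G}\{\alpha,\theta\otimes v\}=\sum_{g\in G}\phi_Z(g)\,\langle\sigma(g)v,v\rangle .
\end{equation}

Every $\cE$-valued $(1,1)$-form $\beta$ satisfies the pointwise identity
\[\{\beta,\beta\}=\big(|\tr\beta|^2-|\beta|^2\big)\,\frac{\omega^2}{2}.\]
For a real scalar form with eigenvalues $a,b$, this reads $2ab=(a+b)^2-a^2-b^2$. The general case follows by expanding in an orthonormal basis and taking real and imaginary parts.

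Apply the identity to $\beta=\alpha+i\partial\bar\partial u$, where $u\in C_c^\infty(M,\cE)$. Since $\cE$ is flat and unitary, Stokes' theorem gives $\int\{\beta,\beta\}=\int\{\alpha,\alpha\}$. Also $\tr(i\partial\bar\partial u)=-\frac12\Delta u$ with $\Delta=d^*d$, because $\omega$ is K\"ahler. Therefore
\begin{equation}\label{eq:est}
\int_M\{\alpha,\alpha\}\leq\big\|\tr\alpha-\tfrac12\Delta u\big\|_{L^2}^2\qquad\text{for all }u\in C_c^\infty(M,\cE).
\end{equation}

We claim that $\Delta\big(C_c^\infty(M,\cE)\big)$ is dense in $L^2(M,\cE)$. Let $w\in L^2(M,\cE)$ be orthogonal to it. In a flat orthonormal frame the coordinates of $w$ are harmonic functions, and interior elliptic estimates, summed over the coordinates, show that $w$ is smooth. For a real function $\chi$ with compact support, integrating $\langle\Delta w,\chi^2w\rangle=0$ by parts gives
\[\|\chi\,dw\|_{L^2}\leq2\,\sup|d\chi|\cdot\|w\|_{L^2}.\]
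By completeness there are cutoff functions $\chi$ exhausting $M$ with $\sup|d\chi|\to0$. Hence $dw=0$. So $w$ corresponds to an invariant vector, and $w=0$. This proves the claim.

The right side of (\ref{eq:est}) can thus be made arbitrarily small, and the inequality follows from (\ref{eq:unfold}). If $G$ is infinite, then $\ell^2(G)$ has no nonzero invariant vectors. Taking for $v$ the characteristic function of $1\in G$ gives $Z^2\leq0$.
\end{proof}

\begin{corollary}\label{Cor:T}
If $M$ carries a $\rho$-small divisor $C$ with compact support and $C^2>0$, then $G$ has property \textup{(T)}.
\end{corollary}

\begin{proof}
Write $C=\sum n_iC_i$, and choose an irreducible component $Z_i$ of $q^{-1}(C_i)$. Its normalization is the covering of $\widehat C_i$ defined by the kernel of $\pi_1(\widehat C_i)\to G$. So $Z_i$ is compact, of some finite degree $d_i$ over $C_i$. Put $d\coloneqq\prod d_i$ and $Z\coloneqq\sum n_i(d/d_i)Z_i$. Then $q_*Z=dC$.

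Let $v$ be a unit vector in a unitary representation $\sigma$ without nonzero invariant vectors. By Proposition \ref{Prop:Hodge}, equation (\ref{eq:sum}) and the symmetry of $\phi_Z$,
\[0\geq\sum_g\phi_Z(g)\langle\sigma(g)v,v\rangle=d^2C^2-\frac12\sum_g\phi_Z(g)\,\|\sigma(g)v-v\|^2 .\]
So property (T) holds with $\Sigma=\Supp\phi_Z$ and $\kappa^2=2d^2C^2/\sum_g|\phi_Z(g)|$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
We move the divisor away from the boundary and then apply the previous subsection.

\subsubsection*{Step 1} Reduction to a surface.

We may assume that $H$ is very ample. Let $T$ be the intersection of $n-2$ general members of $|H|$. Then $T$ is a smooth surface, and $B\coloneqq D|_T=\sum B_j$ is a simple normal crossing divisor. Put $V\coloneqq T-B$. By \cite[Theorem 1.1.3]{HL85}, $\pi_1(V)\to\pi_1(U)$ is surjective, and we write $\rho$ also for the composite $\pi_1(V)\to G$. The divisor $C\coloneqq Y|_T$ satisfies $C^2>0$ and has no component in $B$. Each of its components meets the smooth locus of the corresponding component of $Y^o$. So $C|_V$ is $\rho$-small by Section \ref{sect:small}.

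We claim that $\rho(\gamma_j)$ has finite order whenever $B_j$ meets $\Supp C$. Let $x$ be a point of intersection. Suppose first that $x$ lies on no other component of $B$. A small loop around $x$ on a branch of $C$ is freely homotopic in $V$ to $\gamma_j^a$, where $a>0$ is the intersection number of the branch with $B_j$. The image of this loop has finite order, since $C|_V$ is $\rho$-small.

Suppose next that $x\in B_j\cap B_k$ with $k\ne j$. Being general, $T$ avoids the components of $\Supp Y\cap D_j\cap D_k$ of dimension at most $n-3$. So $\Supp Y$ contains a component of $D_j\cap D_k$, and the claim follows from assumption (\ref{h2}).

\subsubsection*{Step 2} Reduction to a compact divisor.

Write $B=B'+B''$, where $B'$ is the sum of the components meeting $\Supp C$. Choose $e\geq1$ such that $\rho(\gamma_j)^e=1$ for all $B_j\subset B'$. By Kawamata's covering lemma \cite[Proposition 4.1.12]{Laz04}, there is a finite surjective morphism $f\colon T'\to T$ from a smooth projective surface such that all multiplicities of $f^*B_j$ are divisible by $e$, for every $B_j\subset B'$. Put
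\[V'\coloneqq f^{-1}(V)\ \subset\ M\coloneqq T'-f^{-1}(B'').\]
The kernel of the surjection $\pi_1(V')\to\pi_1(M)$ is normally generated by the meridians of the components of $f^{-1}(B')$. Each of these maps to a conjugate of a power of some $\gamma_j^e$ with $B_j\subset B'$. Hence $\rho\circ f_*$ descends to a homomorphism $\rho'\colon\pi_1(M)\to G$. Its image $G'$ has finite index, because $V'\to V$ is a finite covering over a dense Zariski open set.

The divisor $C'\coloneqq f^*C$ has compact support in $M$. It is $\rho'$-small by Section \ref{sect:small}, and $C'^2=\deg f\cdot C^2>0$.

\subsubsection*{Step 3} Property (T).

Like every smooth quasiprojective variety, $M$ admits a complete K\"ahler metric. By Corollary \ref{Cor:T}, $G'$ has property (T). Hence so does $G$.

\subsubsection*{Step 4} Linear representations.

Let $\tau\colon G\to\GL(m,\K)$ be a representation. Let $q\colon\widetilde M\to M$ be the Galois covering with group $\tau(G')$. Since $C'^2>0$, there is a connected component $P$ of $\Supp C'$ such that the part $C_P$ of $C'$ supported on $P$ has $C_P^2>0$. By Theorem \ref{Thm:Sh}, $\pi_1(P)$ has finite image in $\tau(G')$. So a connected component of $q^{-1}(P)$ is a finite covering of $P$. The part $Z$ of $q^*C_P$ supported on this component is compact, and $Z^2$ is a positive multiple of $C_P^2$. By the last assertion of Proposition \ref{Prop:Hodge}, $\tau(G')$ is finite. Hence $\tau(G)$ is finite.
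\end{proof}

We close the section with the two consequences stated in the introduction.

\begin{proof}[Proof of Corollary \ref{Cor:normal}]
We may assume that $Y$ is Cartier and $H$ is very ample. The intersection $T$ of $n-2$ general members of $|H|$ is a normal surface. Both maps in
\[\pi_1(T\cap X_{\rm reg})\to\pi_1(X_{\rm reg})\to\pi_1(X)\]
are surjective. So a resolution $\mu\colon T'\to T$ that is an isomorphism over $T_{\rm reg}$ induces a surjection $\rho\colon\pi_1(T')\to\pi_1(X)$. A component of $\mu^*(Y|_T)$ either maps to a point of $X$, or maps into some $Y_i$ and meets its smooth locus. In both cases it is $\rho$-small. Since $(\mu^*(Y|_T))^2=Y^2\cdot H^{n-2}>0$, Theorem \ref{Thm:main} applies to $T'$ with empty boundary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Kesten}]
Suppose that $G\coloneqq\pi_1(X)/N(C)$ is infinite. The map $\widehat C\to X$ lifts to the covering $X_G$, and the image $Z$ of the lift is birational to $C$. Hence $gZ\ne Z$ and $\phi_Z(g)\geq0$ for $g\neq1$. Adjunction on $X$ and on $X_G$ gives $Z^2-2\delta(Z)=C^2-2\delta$. Put
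\[a(1)\coloneqq2\delta(Z),\qquad a(g)\coloneqq\phi_Z(g)\quad(g\neq1).\]
The function $a$ is symmetric with nonnegative integer values, and $\sum_ga(g)=2\delta$ by (\ref{eq:sum}). Let $\lambda$ be the regular representation. Then $A\coloneqq\sum_ga(g)\lambda(g)$ is the adjacency operator of a $2\delta$-regular graph with vertex set $G$, in which loops and multiple edges are allowed. Proposition \ref{Prop:Hodge} says that $A\leq(2\delta-C^2)\,\mathrm{Id}$.

Since $A$ has nonnegative matrix entries, the top of its spectrum is $\|A\|$. Each component of the graph is covered by the $2\delta$-regular tree, and so has at least as many closed walks of each length at a given vertex. Thus $\|A\|$ is at least the spectral radius of the tree, which is $2\sqrt{2\delta-1}$ by Kesten \cite{Kes59}. Therefore $C^2\leq2\delta-2\sqrt{2\delta-1}$, a contradiction.
\end{proof}

\section{Nori's question on ball quotients}

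In this section we prove Theorem \ref{Thm:counter} and Corollary \ref{Cor:rational}. We keep the notation of Section \ref{sect:ball}. Fix $\epsilon\in(0,1)$. By Theorem \ref{Thm:MT}, we can choose $v$ so that $C_0\coloneqq C_v$ is ample and
\begin{equation}\label{eq:C0}
C_0^2>\epsilon^{-1}\,K_{X_0}\cdot C_0 .
\end{equation}
Write $\Lambda\coloneqq\Lambda_v$.

\subsection{An infinite quotient}

\begin{lemma}\label{Lem:malnormal}
The subgroup $\Lambda\subset\Gamma$ is quasiconvex and malnormal.
\end{lemma}

\begin{proof}
It is quasiconvex because it acts cocompactly on the convex subset $\D_v\subset\B$. This action is also free, so every $\lambda\in\Lambda-\{1\}$ is a hyperbolic element of $\SU(1,1)$. The eigenvalues of $\lambda$ on $v^\perp$ thus have absolute value different from $1$, and the space of vectors fixed by $\lambda$ is $\C v$. If $\lambda$ also lies in $\gamma\Lambda\gamma^{-1}$, then it fixes $\gamma v$, so $\gamma v\in\C v$. Hence $\gamma$ preserves $\D_v$, that is, $\gamma\in\Lambda$.
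\end{proof}

From now on, $p$ denotes a prime with $p\equiv1\bmod8$, so that $p$ splits completely in $E$. Choose a prime $\mathfrak P$ of $E$ above $p$. Let $r_p\colon\Gamma\to\SL(3,\F_p)$ be reduction modulo $\mathfrak P$, and put
\[\Lambda_p\coloneqq\Lambda\cap\ker r_p,\qquad N_p\coloneqq\nc{\Lambda_p}\lhd\Gamma .\]
Note that $N_p\subset\ker r_p$.

\begin{proposition}\label{Prop:infinite}
For all large $p$, the group $\Gamma/N_p$ is infinite and hyperbolic.
\end{proposition}

\begin{proof}
A given nontrivial element of $\Gamma$ lies in $\ker r_p$ for only finitely many $p$. So for large $p$, the subgroup $\Lambda_p$ avoids the finite set $\Phi$ given by Lemma \ref{Lem:malnormal} and Theorem \ref{Thm:Dehn}. Then $\Gamma/N_p$ is hyperbolic, and $N_p$ is a free product of surface groups. In particular, $N_p$ has a two-dimensional classifying space, and $H_4(N_p,\Z)=0$. If $N_p$ had finite index, then $N_p\backslash\B$ would be a closed oriented aspherical $4$-manifold, and $H_4(N_p,\Z)$ would be $\Z$. So the index is infinite.
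\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:counter} (\ref{c2})]
Fix $p$ as in Proposition \ref{Prop:infinite}. Let $X\coloneqq(\ker r_p)\backslash\B$, and let $Y\subset X$ be the preimage of $C_0$. It is reduced and ample. Its components are the images of the discs $\gamma\D_v$ for $\gamma\in\Gamma$. The stabilizer of $\gamma\D_v$ in $\ker r_p$ is $\gamma\Lambda_p\gamma^{-1}$, and this is the fundamental group of the normalization of the corresponding component. Hence $N(Y)=N_p$. So $\pi_1(X)/N(Y)$ has finite index in $\Gamma/N_p$, and is infinite and hyperbolic.
\end{proof}

\subsection{An irreducible curve}

The divisor $Y$ above has many components. We now find an intermediate cover on which a single component accounts for almost all of the preimage of $C_0$.

Let $\xi\coloneqq h(\,\cdot\,,v)/h(v,v)$. This linear form is preserved by $\Lambda$, and $\xi(v)=1$. For large $p$, both $v$ and $\xi$ are integral at $\mathfrak P$. Denote their reductions by $v_p$ and $\xi_p$. Then
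\[\F_p^3=\F_p\,v_p\oplus W,\qquad W\coloneqq\ker\xi_p .\]

The algebraic groups $\SU(h)$ and $\SU(v^\perp)$ over $\Q(\sqrt2)$ are simple, simply connected, and noncompact at one real place. At the place below $\mathfrak P$ they become $\SL(3,\Q_p)$ and $\SL(v^\perp\otimes_EE_{\mathfrak P})$. Strong approximation \cite[Theorem 7.12]{PR94} therefore gives, for all large $p$,
\begin{equation}\label{eq:SA}
r_p(\Gamma)=\SL(3,\F_p),\qquad r_p(\Lambda)=\SL(W),
\end{equation}
where $\SL(W)$ acts trivially on $v_p$.

\begin{lemma}\label{Lem:flag}
There is a full flag in $\F_p^3$ whose stabilizer in $\SL(W)$ is trivial.
\end{lemma}

\begin{proof}
Let $w_1,w_2$ be a basis of $W$. Take the line spanned by $v_p+w_1$ inside the plane spanned by $v_p+w_1$ and $w_2$. An element of $\SL(W)$ preserving the line fixes $w_1$. If it also preserves the plane, then it preserves $\F_pw_2$, which is the intersection of the plane with $W$. Having determinant $1$, it is the identity.
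\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:counter} (\ref{c1})]
Let $p$ be large, and let $\Gamma'\subset\Gamma$ be the stabilizer of the flag in Lemma \ref{Lem:flag}. Then
\[\ker r_p\subset\Gamma'\qquad\text{and}\qquad\Gamma'\cap\Lambda=\Lambda_p .\]
Put $X\coloneqq\Gamma'\backslash\B$. By (\ref{eq:SA}), the degree of the covering $f\colon X\to X_0$ is the number of full flags,
\[d=(p^2+p+1)(p+1).\]
Let $C\subset X$ be the image of $\D_v$. It is an irreducible curve with smooth branches and normalization $\Lambda_p\backslash\D_v$.

The group $N(C)$ is the normal closure of $\Lambda_p$ in $\Gamma'$, so $N(C)\subset N_p\subset\Gamma'$. Thus $\pi_1(X)/N(C)$ surjects onto $\Gamma'/N_p$. This group has finite index in $\Gamma/N_p$, so it is infinite and hyperbolic by Proposition \ref{Prop:infinite}.

It remains to estimate $C^2$. By (\ref{eq:SA}), the degree of $C$ over $C_0$ is $[\Lambda:\Lambda_p]=p^3-p$. Write $f^*C_0=C+R$. Then $R$ is reduced and $f_*R=eC_0$, where
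\[e=d-(p^3-p)=2p^2+3p+1 .\]
Distinct components of $R$ meet nonnegatively, so applying (\ref{eq:prop}) to each of them gives
\[R^2\geq-\tfrac13K_X\cdot R=-\tfrac e3\,K_{X_0}\cdot C_0 .\]
Consequently
\[C^2=(f^*C_0-R)^2\geq(d-2e)\,C_0^2-\tfrac e3\,K_{X_0}\cdot C_0,\]
while $K_X\cdot C=(d-e)\,K_{X_0}\cdot C_0$. As $p\to\infty$ we have $e/d\to0$. So (\ref{eq:C0}) implies
\[C^2>\epsilon^{-1}K_X\cdot C>0\]
for large $p$. By (\ref{eq:prop}), we obtain $0<2\delta(C)<(1+\epsilon/3)\,C^2$. Hence $C^2>(2-\epsilon)\,\delta(C)>0$.
\end{proof}

\subsection{Rational curves on normal surfaces}

Corollary \ref{Cor:rational} follows from Theorem \ref{Thm:counter} (\ref{c2}) and the next lemma.

\begin{lemma}
Let $Y$ be a reduced ample divisor on a smooth projective surface $X$. There is a normal projective surface $S$ with $\pi_1(S)\simeq\pi_1(X)/N(Y)$ that carries an effective ample Cartier divisor with rational components.
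\end{lemma}

\begin{proof}
Let $\mu\colon X'\to X$ be a composition of blowups at points over $Y$ such that the strict transform $Y'$ is the disjoint union of the curves $\widehat Y_i$. Choose an exceptional divisor $\Theta$ with $-\Theta$ relatively ample. For large $a$, the divisor $a\mu^*Y-\Theta$ is ample and effective, with support $\mu^{-1}(Y)$. Let $A$ be a multiple of it so large that $A$ and $A-Y'$ are very ample and $A-Y'$ is effective.

Choose $A_1\in|A|$ meeting $Y'$ transversally, and let $\nu\colon X''\to X'$ be the blowup of the finite set $A_1\cap Y'$. Denote by $Y''$ and $A_1''$ the strict transforms of $Y'$ and $A_1$. They are disjoint, and
\[L\coloneqq Y''+\nu^*(A-Y')\sim A_1''.\]
Since $A-Y'$ is very ample, the base locus of $|L|$ lies in $Y''\cap A_1''$, which is empty. The divisor $L$ has degree zero on the components of $Y''$. It has positive degree on every other irreducible curve. Indeed, a $\nu$-exceptional curve meets $Y''$, and $\nu^*(A-Y')$ is positive on every curve that is not $\nu$-exceptional.

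The Stein factorization of the morphism defined by $|L|$ is therefore a birational morphism $c\colon X''\to S$ onto a normal projective surface. It contracts the components of $Y''$ to distinct points and is an isomorphism elsewhere. By van Kampen's theorem, $\pi_1(S)\simeq\pi_1(X)/N(Y)$.

Finally, $\cO(L)$ is the pullback of an ample line bundle on $S$, and $c_*\cO_{X''}=\cO_S$. So $L=c^*L_S$ for an effective ample Cartier divisor $L_S$. The components of $L$ outside $Y''$ are exceptional for $\mu\circ\nu$. Hence all components of $L_S$ are rational.
\end{proof}

\end{document}
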